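\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\ga}{\Gamma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\crg}{C_r^*(\ga)}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Weak Amenability and Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this note we prove that the mapping class group $\ga$ of an orientable surface of finite type is weakly amenable. Equivalently, $\crg$ has the completely bounded approximation property. We replace finite rank maps by kernels on $\ga\times\ga$, and we admit kernels which are not invariant. An average of invariant kernels over many scales turns out to be close to an average of non-invariant ones whose norms can be estimated. The result applies to the braid groups. Combined with known theorems, it gives uniqueness of Cartan subalgebras for actions of mapping class groups.
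\end{abstract}
\maketitle

\section{Introduction}

Let $\ga$ be a countable group. A function $\varphi:\ga\to\C$ has {\it Herz--Schur norm\/} at most $C$ if there are vectors $\zeta_x$, $\eta_y$ in a Hilbert space such that
\[
\varphi(x^{-1}y)=\langle\zeta_x,\eta_y\rangle
\quad\text{and}\quad \|\zeta_x\|\,\|\eta_y\|\le C,
\quad\text{for all $x,y\in\ga$.}
\]
The group is {\it weakly amenable\/} if the constant function $1$ is a pointwise limit of finitely supported functions of uniformly bounded Herz--Schur norm \cite{CH}. This holds precisely when $\crg$ has the completely bounded approximation property \cite{Haa,BO}.

Hyperbolic groups are weakly amenable \cite{Oz2}, as are groups acting properly on finite dimensional CAT(0) cube complexes \cite{GH,Miz}. Lattices in simple Lie groups of higher rank are not \cite{Haa}. The mapping class group $\Mod(S)$ of a surface $S$ has features in common with each of these classes. Kida and Hamenst\"adt proved the following \cite{Kida1,Ham}.

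\begin{thm}
If $S$ is an orientable surface of finite type, then $\Mod(S)$ is exact.
\end{thm}

Exactness is much weaker than weak amenability. The exact group $SL_3(\Z)$ fails even the approximation property of Haagerup and Kraus \cite{HK,LS}, and its reduced $C^*$-algebra has recently been shown to fail that of Grothendieck \cite{SL3}. On the geometric side, $\Mod(S)$ has finite asymptotic dimension and virtually acts properly on a finite product of quasi-trees \cite{BBF1,BBF2}. These theorems describe distances only up to bounded errors, and a bounded error can have infinite norm as a Schur multiplier. To our knowledge it has remained open whether mapping class groups, or even all braid groups, are weakly amenable.

Our use of kernels resembles that of Guentner and Kaminker \cite{GK}. They study a finite rank map $\Phi$ from $\crg$ to the uniform Roe algebra through the kernel
\[
u(s,t)=\langle\delta_s,\Phi(st^{-1})\delta_t\rangle .
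\]
Approximations of the inclusion become approximate units of kernels, which need not be invariant, and a sum along a sparse subsequence then produces the object they want. Exactness is equivalent to the existence of such an approximate unit which is positive definite and of finite width \cite{GK,Oz1}. Weak amenability replaces positivity by a norm bound, but demands invariance. We will use non-invariant kernels, and a sum over a sparse sequence of scales, to bound the norms of invariant ones.

\begin{thm}\label{main}
Let $S$ be a connected orientable surface of finite type, possibly with punctures and boundary. Then $\Mod(S)$ is weakly amenable. In particular, every braid group is weakly amenable.
\end{thm}

The bounded errors are controlled by Theorem~\ref{equality}. It says that relations such as disjointness of curves are finite unions of relations of the form $f(x)=f'(y)$, where $f$ and $f'$ are not equivariant.

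Several ingredients are adapted from earlier work. The decomposition of a radial kernel along geodesics to a base point is Ozawa's \cite{Oz2}. Tight geodesics were used as a substitute for local finiteness by Kida and by Bell and Fujiwara \cite{Kida1,BF}. Reduced words in subsurface groups appear in the work of Disarlo, Koberda and de la Nuez Gonz\'alez \cite{DKN}. Our induction on complexity follows the pattern of \cite{BHS}. Summation along a sparse subsequence of an approximate unit goes back to Akemann and Walter \cite{AW}.

\section{Kernels and Schur norms}

We collect here the estimates on kernels to be used later. It will be convenient to allow kernels which are only partially defined.

Let $\Sigma\subseteq I\times J$. We call the elements of $I$ {\it rows\/} and those of $J$ {\it columns}. For $u:\Sigma\to\C$ let $\|u\|_\Sigma\in[0,\infty]$ be the infimum of $\sup\|\zeta_i\|\sup\|\eta_j\|$ over all families of vectors with
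\[
u(i,j)=\langle\zeta_i,\eta_j\rangle,\quad\text{for all $(i,j)\in\Sigma$.}
\]
The norm of a relation is the norm of its characteristic function. An {\it equality relation\/} is one of the form $f(i)=f'(j)$, where $f$ and $f'$ are arbitrary maps into a common set.

\begin{lem}\label{schur}
The norm has the following properties.
\begin{enumerate}
\item It is subadditive and submultiplicative. It does not increase under restriction, or under composition with maps on the rows and columns. A function of the row alone, or of the column alone, has norm at most its supremum.
\item If $u$ vanishes unless $f(i)=f'(j)$, then $\|u\|$ is the supremum of its norms on the blocks $f(i)=f'(j)=\lambda$. In particular, equality relations have norm at most $1$.
\item Let $u=\sum_m u_m1_{I_m\times J_m}$, where $u_m$ has norm at most $c$ on $\Sigma\cap(I_m\times J_m)$. If each row lies in at most $a$ of the $I_m$, and each column in at most $b$ of the $J_m$, then $\|u\|\le c\sqrt{ab}$.
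\item If $\Sigma_1,\dots,\Sigma_n$ partition $\Sigma$, then $\|u\|_\Sigma\le\sum_m\|1_{\Sigma_m}\|_\Sigma\|u\|_{\Sigma_m}$.
\item Suppose that $|u|\le1$, and that $u(i,j)$ is determined by $i$ together with the truth values at $(i,j)$ of $n$ relations of norm at most $c$. Then $\|u\|\le(1+2c)^n$.
\item For $f_1,f_2\in l^2(\Z)$ the kernel $(f_1*f_2)(a+b)$ on $\Z\times\Z$ has norm at most $\|f_1\|_2\|f_2\|_2$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i)--(iii), rescale each representation so that its two suprema agree, and take direct sums or tensor products. For (iv), note that vectors representing $u$ on $\Sigma_m$ define a kernel on all of $\Sigma$. For (v), write $u$ as a sum over the $2^n$ possible truth values. Each term is a function of the row times $n$ factors, each a relation or its complement, and these have norms at most $c$ and $1+c$. Finally, $(f_1*f_2)(a+b)=\sum_nf_1(a+n)f_2(b-n)$.
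\end{proof}

The next lemma is the means by which non-invariant kernels will control invariant ones. The constant $M$ may be very large.

\begin{lem}\label{average}
Let $u_\lambda$ and $v_\lambda$ be kernels on $\Sigma\subseteq X\times X$, indexed by a finite set $\Lambda$, with $\|u_\lambda\|\le M$ and $\|v_\lambda\|\le C$. Suppose that $u_\lambda=v_\lambda$ on $\Sigma\cap(X_\lambda\times X_\lambda)$, and that each $x\in X$ lies outside $X_\lambda$ for at most $\varepsilon|\Lambda|$ indices. Then
\[
\Big\|\frac1{|\Lambda|}\sum_\lambda u_\lambda\Big\|\le C+2(M+C)\sqrt\varepsilon .
\]
\end{lem}

\begin{proof}
The kernel $u_\lambda-v_\lambda$ is supported in the disjoint union of $X_\lambda^c\times X$ and $X_\lambda\times X_\lambda^c$. Apply Lemma~\ref{schur}(iii) to each of the two resulting sums.
\end{proof}

\section{Products of subsurface groups}

Weak amenability passes to subgroups. Gluing a one-holed torus to each boundary component embeds the mapping class group of a bordered surface in that of a surface without boundary \cite[Theorem~3.18]{FM}. Apart from cases in which the group is finite, cyclic or $SL_2(\Z)$, all of which are weakly amenable, we may therefore assume that $S$ has no boundary and has complexity $\kappa\ge1$. Here the complexity of a surface of genus $g$ with $n$ punctures and boundary components is $3g-3+n$. From now on $\ga=\Mod(S)$.

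A {\it domain\/} is an isotopy class of essential connected subsurfaces, other than pairs of pants. We include $S$ and the essential annuli. Write $\xi(Y)$ for the complexity of $Y$, with $\xi(Y)=0$ for an annulus. There are finitely many orbits of domains. A family of pairwise disjoint domains of equal complexity has at most $\kappa$ members.

Write $Y\le Z$ if $Y$ can be isotoped into $Z$. An annulus around a boundary curve of $Z$ thus satisfies $Y\le Z$, and is also disjoint from $Z$. If $Y\le Z$ and $Y\ne Z$, then $\xi(Y)<\xi(Z)$. Two domains {\it overlap\/} if they are neither disjoint nor comparable.

Let $P_Y\subseteq\ga$ be the group of classes supported in $Y$. Then $gP_Yg^{-1}=P_{gY}$, and $Y\le Z$ implies $P_Y\subseteq P_Z$. If $Y$ and $Z$ are disjoint, then $P_Y$ fixes $Z$ and commutes with $P_Z$. For an annulus, $P_Y$ is generated by the Dehn twist $T_Y$.

Let $\CC(Y)$ be the curve graph of $Y$, with metric $d$, and let $\pi_Y$ be the subsurface projection \cite{MM2}. A curve {\it cuts\/} $Y$ if its projection is non-empty. When two domains overlap, each is cut by the boundary of the other. Fix a clean marking $\mu$, regarded as a finite filling set of curves, and write $\pi_Y(x)=\pi_Y(x\mu)$ for $x\in\ga$. Put $d_Y(a,b)=\diam(\pi_Y(a)\cup\pi_Y(b))$. This is equivariant and satisfies the triangle inequality. We use the following standard facts \cite{MM1,MM2,Beh}, in which $B$ is a positive integer depending on $S$ and $\mu$.

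\begin{itemize}
\item[(P1)] The projection of a multicurve to any domain has diameter at most $B$. The projections of any fixed finite set of curves have diameters bounded independently of the domain.
\item[(P2)] If $Y$ and $Z$ overlap, then $\min\{d_Y(x,\partial Z),d_Z(x,\partial Y)\}\le B$ for all $x\in\ga$.
\item[(P3)] If $Y$ is not an annulus, then $\CC(Y)$ is connected and hyperbolic, and $P_Y$ has finitely many orbits of vertices and edges.
\item[(P4)] If $Y$ is an annulus, there are integers $\tau_Y(x)$, with $\tau_Y(e)=0$, such that $d_Y(T_Y^nx,y)$ is within $B$ of $|n+\tau_Y(x)-\tau_Y(y)|$ for all $n$, $x$ and $y$.
\end{itemize}
By (P1), $d_Y(x,xg)$ is bounded in terms of $g$ alone.

\begin{lem}\label{moves}
Let $A$ be a domain.
\begin{enumerate}
\item The numbers $d_Y(x,xp)$, for $x\in\ga$, $p\in P_A$ and $Y\not\le xA$, are bounded.
\item There is a map $r_A:\ga\to\ga$ such that $r_A(x)\in xP_A$ and $d_{xA}(e,r_A(x))$ is bounded.
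\end{enumerate}
\end{lem}

\begin{proof}
For (i) we may take $x=e$. Consider the curves of $\partial A$, together with finitely many curves filling those complementary components which are not pairs of pants. Each is fixed by $P_A$. If $Y\not\le A$, one of them, say $\omega$, cuts $Y$. Then $d_Y(e,p)\le d_Y(e,\omega)+d_{p^{-1}Y}(\omega,e)$, and (P1) applies. For (ii), (P3) or (P4) provides $h\in P_{xA}$ with $d_{xA}(e,hx)$ bounded, and $hx\in xP_A$.
\end{proof}

A {\it product\/} is an expression $\Pi=P_{A_1}\cdots P_{A_m}g$ with $m\ge0$ and $g\in\ga$. We also regard it as a subset of $\ga$. Let $\E_\xi$ be the class of finite unions of products whose domains have complexity at most $\xi$, and put $\E=\E_\kappa$. Thus $\E_{-1}$ consists of the finite sets. Since $gP_A=P_{gA}g$, each class is closed under multiplication of sets.

\begin{lem}\label{balls}
Let $A$ be a domain and let $c\ge0$.
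\begin{enumerate}
\item The stabilizer $\Stab(A)$ belongs to $\E$. If $A$ is not an annulus, so does $\{s\in\Stab(A):d(a',sa)\le c\}$, for any vertices $a,a'$ of $\CC(A)$.
\item There is $E\in\E_{\xi(A)-1}$ with $\{p\in P_A:d_A(e,p)\le c\}\subseteq E\subseteq P_A$.
\end{enumerate}
\end{lem}

\begin{proof}
Cut $S$ along a multicurve. The groups $P_Y$, for the resulting domains and for the annuli around the curves, commute, and their product has finite index in the stabilizer of the multicurve. Hence $\Stab(A)$ belongs to $\E$, as do its vertex stabilizers in $\CC(A)$ when $A$ is not an annulus. The same argument inside $A$ shows that the vertex stabilizers in $P_A$ belong to $\E_{\xi(A)-1}$.

Let $H$ be $\Stab(A)$ or $P_A$, and put $H_c(a',a)=\{s\in H:d(a',sa)\le c\}$. By (P3), $H_0(a',a)$ and $H_1(a',a)$ are finite unions of double cosets of vertex stabilizers. Moreover, $H_{c+1}(a',a)$ is the union of the sets $H_c(a',b)H_1(b,a)$, where $b$ runs over finitely many orbit representatives. This proves both statements, except for (ii) in the case of an annulus, where the set is finite by (P4).
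\end{proof}

We may now state the main result of this section.

\begin{thm}\label{equality}
If $E\in\E$, the relation $x^{-1}y\in E$ on $\ga\times\ga$ is a finite union of equality relations. In particular, it has finite norm.
\end{thm}

\begin{proof}
A {\it selector\/} is a composition $\sigma=r_{A_m}\circ\dots\circ r_{A_1}$, possibly the identity. Putting $[\sigma]=P_{A_1}\cdots P_{A_m}$, we have $\sigma(x)\in x[\sigma]$. A {\it configuration\/} is a triple $(\sigma,\Pi,\sigma')$, consisting of two selectors and a product, such that $[\sigma]\Pi[\sigma']^{-1}\subseteq E$. It {\it covers\/} the pair $(x,y)$ if $\sigma(x)^{-1}\sigma'(y)\in\Pi$. In that case $x^{-1}y\in E$.

Call a configuration {\it flat\/} if the domains of $\Pi$ are pairwise disjoint. Then $\Pi=Qg$ for a subgroup $Q$, and the pairs covered form the equality relation $\sigma(x)Q=\sigma'(y)g^{-1}Q$. It is enough to show that finitely many flat configurations cover all pairs with $x^{-1}y\in E$.

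Suppose not. As there are only countably many configurations, there is a sequence of such pairs of which each flat configuration covers only finitely many terms. The {\it rank\/} of a configuration is the tuple $(n_\kappa,\dots,n_0)$, where $n_\xi$ counts the domains of complexity $\xi$ in $\Pi$. The lexicographic order on ranks is a well ordering. Some configuration covers infinitely many terms, since $E$ is a finite union of products. Choose one, $(\sigma,\Pi,\sigma')$, of least rank, and discard the terms which it does not cover. We will show that it is flat.

We suppress the index of the sequence, and write $x$ and $y$ for the images of the two entries under $\sigma$ and $\sigma'$. Thus
\[
x^{-1}y=p_1\cdots p_mg,\qquad p_i\in P_{A_i},
\]
where $A_i$ and $g$ are fixed while $x$, $y$ and $p_i$ vary. Put
\[
z_i=xp_1\cdots p_i,\qquad U_i=z_{i-1}A_i=z_iA_i .
\]
Passing to subsequences does not affect the minimality of the rank. We may therefore assume that the relations of inclusion and disjointness among the $U_i$ are constant, and that each distance considered below is bounded or tends to infinity.

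We will use one observation repeatedly. If $U_i$ is disjoint from $U_{i+1},\dots,U_l$, then $A_i$ is disjoint from $A_{i+1},\dots,A_l$ and $U_i=z_lA_i$. This follows by induction, since disjointness of $A_i$ and $A_l$ implies $p_lA_i=A_i$. The same holds for indices preceding $i$.

\smallskip
{\it Step 1: $d_{A_i}(e,p_i)\to\infty$ for each $i$.} Otherwise, by Lemma~\ref{balls}(ii), infinitely many $p_i$ lie in a single product which is contained in $P_{A_i}$ and involves only domains of smaller complexity. Substituting it for $P_{A_i}$ lowers the rank.

\smallskip
{\it Step 2: $U_i\not\le U_j$ for $i\ne j$.} Otherwise choose $U_i\le U_j$ with $|i-j|$ least. We assume $i<j$, the other case being symmetric. Let $i<l<j$. Then $U_l$ is comparable with no other domain among $U_i,\dots,U_j$. By Step~1 and Lemma~\ref{moves}(i), $d_{U_l}(z_i,z_{j-1})\to\infty$.

If $U_l$ overlapped $U_i$, it would also overlap $U_j$. The disjoint multicurves $\partial U_i=z_i\partial A_i$ and $\partial U_j=z_{j-1}\partial A_j$ would then both cut $U_l$, and (P1) would bound this distance. So every such $U_l$ is disjoint from $U_i$. By the observation, $P_{A_i}$ commutes with the intervening factors and is contained in $P_{A_j}$. Deleting it leaves the set $\Pi$ unchanged and lowers the rank, a contradiction.

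It follows that any two of the $U_i$ are disjoint or overlap. By Lemma~\ref{moves}(i),
\begin{equation}\label{ends}
\begin{aligned}
&d_{U_i}(x,z_l)\text{ is bounded for }l<i,\\
&d_{U_i}(z_l,y)\text{ is bounded for }l\ge i.
\end{aligned}
\end{equation}
In particular $d_{U_i}(x,y)\to\infty$. Call $i$ {\it initial\/} if $U_i$ is disjoint from all the earlier domains, and {\it final\/} if it is disjoint from all the later ones.

\smallskip
{\it Step 3: $d_{U_i}(e,y)\to\infty$ if $i$ is initial, and $d_{U_i}(e,x)\to\infty$ if $i$ is final.} Let $i$ be initial. Moving $P_{A_i}$ to the front, we may assume $i=1$. Since $P_{A_1}\Pi=\Pi$, the triple $(r_{A_1}\sigma,\Pi,\sigma')$ is a configuration of the same rank which covers the sequence. In the new factorization $p_1$ is replaced by $p_1'=r_{A_1}(x)^{-1}z_1$, and
\[
d_{A_1}(e,p'_1)\le d_{U_1}(r_{A_1}(x),e)+d_{U_1}(e,y)+d_{U_1}(y,z_1).
\]
The left side tends to infinity by Step~1, and the outer terms on the right are bounded. This gives the first assertion. For the second, move $P_{A_i}$ to the end and replace $\sigma'$ by $r_{g^{-1}A_i}\sigma'$.

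\smallskip
{\it Step 4: every index is initial.} Suppose that $i<j$, that $U_i$ and $U_j$ overlap, and that $d_{U_i}(e,y)\to\infty$. By \eqref{ends} and (P1), both $d_{U_i}(\partial U_j,y)$ and $d_{U_j}(\partial U_i,x)$ are bounded. Hence $d_{U_i}(e,\partial U_j)\to\infty$, and (P2) shows that $d_{U_j}(e,\partial U_i)$ is bounded. Thus $d_{U_j}(e,x)$ is bounded and $d_{U_j}(e,y)\to\infty$.

By Step~3 and induction on $j$, we conclude that $d_{U_j}(e,y)\to\infty$ for all $j$, and that $d_{U_j}(e,x)$ is bounded whenever $j$ is not initial. The largest non-initial index, if there were one, would be final, contradicting Step~3.

\smallskip
By the observation, the $A_i$ are pairwise disjoint. The configuration is flat, contrary to the choice of the sequence.
\end{proof}

\section{Weak amenability}

We will cut down the support of a multiplier one complexity at a time. Fix a finite symmetric generating set for $\ga$ containing $e$, and a set $\RR$ of representatives for the orbits of domains. Fix also $\xi$ with $0\le\xi\le\kappa$. Let $\Omega$ be the union of the generating set and the groups $P_A$ with $A\in\RR$ and $\xi(A)\le\xi$, and let $\rho$ be the associated left invariant word metric. Its balls $\Omega^L$ belong to $\E_\xi$, and every member of $\E_\xi$ lies in one of them. Put
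\[
\Delta_L=\{(x,y):\rho(x,y)\le L\}.
\]

Let $\YY$ be the set of domains of complexity $\xi$. For $Y\in\YY$ with representative $A\in\RR$, put
\[
\ga_Y=\{z:zA=Y\},\qquad \ell_Y(x)=\rho(x,\ga_Y).
\]
A {\it $Y$-step\/} is a step from $z\in\ga_Y$ to $zp$ with $p\in P_A$. It can be written as a step from $z$ to $hz$ with $h\in P_Y$.

Now enlarge $B$, once for all $\xi$. By Lemma~\ref{moves}(i) and (P1) we can arrange that
\begin{equation}\label{path}
d_Y(x,y)\le B(\ell+1)
\end{equation}
whenever $x$ and $y$ are joined by a path of length $\ell$ with no $Y$-step. We can also arrange that $d_Z(z,\partial Y)\le B$ whenever $z\in\ga_Y$ and $Z$ overlaps $Y$.

\begin{lem}\label{delete}
Let $Y\in\YY$.
\begin{enumerate}
\item If a path from $x$ to $y$ has a $Y$-step, there is a shorter path from $hx$ to $y$ for some $h\in P_Y$. A $\rho$-geodesic has at most one $Y$-step.
\item Given $L$ and $c$, the elements $g\in\Omega^L$ with $d_Z(e,g)\le c$ for all $Z\in\YY$ lie in a single member of $\E_{\xi-1}$.
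\end{enumerate}
\end{lem}

\begin{proof}
If the step goes from $z$ to $hz$, translate the part of the path before it by $h$. When there are two $Y$-steps, this operation merges them. For (ii), take a geodesic from $e$ to $g$. If the step from $z$ to $zp$ is a $Z$-step, it is the only one. So $d_A(e,p)\le c+2B(L+1)$ by \eqref{path}, where $A$ represents $Z$. Now apply Lemma~\ref{balls}(ii).
\end{proof}

For an integer $W\ge1$ put $\theta(W)=B(W+3)$ and
\[
\LL_W(x)=\{Y\in\YY:\ell_Y(x)\le W,\ d_Y(e,x)>\theta(W)\}.
\]
Write $Y\prec Z$ if $Y$ and $Z$ overlap and $d_Y(e,\partial Z)>B$. By (P2), this implies $d_Z(e,\partial Y)\le B$.

\begin{lem}\label{lists}
Let $x,y\in\ga$.
\begin{enumerate}
\item Overlapping members of $\LL_W(x)$ are comparable under $\prec$. If $Y\prec Z$ in $\LL_W(x)$, then $\ell_Z(x)<\ell_Y(x)$.
\item The set $\LL_W(x)$ has at most $\kappa(W+1)$ elements.
\item If $Y\prec Z$, and both $d_Z(e,x)$ and $d_Z(e,y)$ exceed $2B$, then $d_Y(x,y)\le2B$.
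\end{enumerate}
\end{lem}

\begin{proof}
Let $Y,Z\in\LL_W(x)$ overlap. By (P2) we may assume $d_Y(x,\partial Z)\le B$, and then $Y\prec Z$. Next suppose $Y\prec Z$, and let $z\in\ga_Y$ be nearest to $x$. Then $d_Z(e,z)\le2B$, so $d_Z(x,z)>B(W+1)$. By \eqref{path}, a geodesic from $x$ to $z$ has a $Z$-step, whence $\ell_Z(x)<\ell_Y(x)$. Members of $\LL_W(x)$ with the same value of $\ell_Y(x)$ are therefore disjoint, which gives (ii). In (iii) we have $d_Z(x,\partial Y)>B$, so $d_Y(x,\partial Z)\le B$, and likewise for $y$.
\end{proof}

To each domain we will attach a kernel which cuts off the projection to it at a scale $R$. The properties required are the following.

\begin{prop}\label{kernels}
There is $C_0\ge1$, depending only on $S$, with the following property. For each $L\ge1$ there is $M_0$ such that, for all sufficiently large integers $R$, there are symmetric kernels $\psi_{Y,R}:\Delta_L\to[0,1]$, $Y\in\YY$, satisfying:
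\begin{enumerate}
\item $\psi_{gY,R}(gx,gy)=\psi_{Y,R}(x,y)$ for all $g\in\ga$;
\item $\psi_{Y,R}(x,y)=1$ if $d_Y(x,y)\le R/2$ or $\max\{\ell_Y(x),\ell_Y(y)\}>L$, and $\psi_{Y,R}(x,y)=0$ if $d_Y(x,y)\ge4R$;
\item $\|\psi_{Y,R}\|_{\Delta_L}\le C_0$;
\item the kernel $\psi_{Y,R}(x,y)$, with rows $(Y,x)$ and columns $y$, has norm at most $M_0$ on the set where $(x,y)\in\Delta_L$ and $Y\notin\LL_L(y)$.
\end{enumerate}
\end{prop}

These kernels are constructed in the next section. We first deduce the main theorem, by way of the following statement.

\begin{prop}\label{step}
Given $L\ge1$ and a finite set $F\subseteq\Omega^L$, there is an invariant kernel $\Psi$ on $\Delta_L$ such that $\|\Psi\|_{\Delta_L}\le C_0^\kappa+1$, $\Psi(e,g)=1$ for $g\in F$, and $\{g:\Psi(e,g)\ne0\}$ lies in a member of $\E_{\xi-1}$.
\end{prop}

\begin{proof}
For large $R$ define
\[
\Psi_R=\prod_{Y\in\YY}\psi_{Y,R}.
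\]
When $R\ge4\theta(L)$, a factor different from $1$ at $(x,y)$ has $Y\in\LL_L(x)\cup\LL_L(y)$, so the product is finite. The kernel $\Psi_R$ is invariant, and $\Psi_R(e,g)=1$ on $F$ for large $R$. By Lemma~\ref{delete}(ii) it has the required kind of support. These three properties pass to finite averages. We will find an average with the required norm.

\smallskip
{\it A bound depending on $L$.} Enumerate each set $\LL_L(x)$ as $Y_1(x),Y_2(x),\dots$. Partition $\Delta_L$ according to the sizes of $\LL_L(x)$ and $\LL_L(y)$, and according to which of the equalities $Y_a(x)=Y_b(y)$ hold. The number of pieces, and their norms, are bounded in terms of $L$.

On each piece $\Psi_R$ is a product of at most $2\kappa(L+1)$ factors. A factor belonging to both lists has norm at most $C_0$, by Proposition~\ref{kernels}(iii) and Lemma~\ref{schur}(ii). A factor belonging to only one has norm at most $M_0$, by Proposition~\ref{kernels}(iv) and symmetry. Lemma~\ref{schur}(iv) now gives $\|\Psi_R\|_{\Delta_L}\le M$, where $M$ is independent of $R$.

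\smallskip
{\it Non-invariant models.} Choose $\varepsilon>0$ with $2(M+C_0^\kappa)\sqrt\varepsilon\le1$. Next choose, in this order, an integer $N\ge2\kappa/\varepsilon$, the number $W=(N+1)L$, and an integer $N'\ge2\kappa(W+1)/\varepsilon$. Finally choose scales $R_1,\dots,R_{N'}$ with $R_{j+1}\ge20R_j$. We take $R_1\ge4\theta(W)$, and so large that all of the above applies. Put
\[
\HH_j(x)=\{Y\in\YY:\ell_Y(x)\le W,\ d_Y(e,x)>5R_j\}\subseteq\LL_W(x).
\]
Let $\MM_j(x)$ consist of those $Y\in\HH_j(x)$ for which no $Z\in\HH_j(x)$ satisfies $Y\prec Z$. Its members are pairwise disjoint by Lemma~\ref{lists}(i), so there are at most $\kappa$ of them. For $1\le i\le N$ let
\[
\MM_{ij}(x)=\{Y\in\MM_j(x):\ell_Y(x)\le iL\}.
\]
Define a kernel on $\Delta_L$ by
\[
v_{ij}(x,y)=\prod_{Y\in\MM_{ij}(x)}\psi_{Y,R_j}(x,y)\quad\text{if }\MM_{ij}(x)=\MM_{ij}(y),
\]
and $v_{ij}(x,y)=0$ otherwise. By Lemma~\ref{schur}(ii), $\|v_{ij}\|\le C_0^\kappa$.

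Let $X_{ij}$ be the set of $x$ satisfying two conditions:
\begin{itemize}
\item[(a)] no $Y\in\YY$ with $\ell_Y(x)\le W$ has $R_j/4<d_Y(e,x)\le5R_j$;
\item[(b)] no $Y\in\MM_j(x)$ has $(i-1)L<\ell_Y(x)\le iL$.
\end{itemize}
For fixed $x$, condition (a) fails for at most $\kappa(W+1)$ values of $j$, by Lemma~\ref{lists}(ii). For each $j$, condition (b) fails for at most $\kappa$ values of $i$. So $x\notin X_{ij}$ for at most $\varepsilon NN'$ pairs $(i,j)$.

\smallskip
{\it Comparison.} We claim that $\Psi_{R_j}(x,y)=v_{ij}(x,y)$ when $(x,y)\in\Delta_L$ and $x,y\in X_{ij}$. Call $Y$ {\it near\/} if $\ell_Y(x)\le iL$ or $\ell_Y(y)\le iL$. Both numbers are then at most $W$. By (a), a near domain is either {\it small\/} for $x$, meaning $d_Y(e,x)\le R_j/4$, or {\it large\/} for $x$, meaning $Y\in\HH_j(x)$. The same holds for $y$.

Suppose first that some near $Y$ is large for one point, say $x$, and small for the other. Then $d_Y(x,y)>4R_j$, so $\Psi_{R_j}(x,y)=0$, and $\ell_Y(x)\le L$ by \eqref{path}. Choose such a $Y$ with $\ell_Y(x)$ least. If $Y\prec Z\in\HH_j(x)$, then $\ell_Z(x)<\ell_Y(x)$. Thus $Z$ is near, and by minimality it is large for $y$. Lemma~\ref{lists}(iii) would give $d_Y(x,y)\le2B$, which is false. Hence $Y$ belongs to $\MM_{ij}(x)$ but not to $\MM_{ij}(y)$, and $v_{ij}(x,y)=0$.

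Suppose now that each near domain is large for both points or small for both. Let $Y\in\MM_{ij}(x)$. By (b), $\ell_Y(y)\le iL$, and $Y\in\HH_j(y)$. If $Y\prec Z\in\HH_j(y)$, then $Z$ is near by Lemma~\ref{lists}(i). So $Z\in\HH_j(x)$, which is impossible. Thus $Y\in\MM_{ij}(y)$, and by symmetry $\MM_{ij}(x)=\MM_{ij}(y)$.

It remains to check that $\psi_{Y,R_j}(x,y)\ne1$ implies $Y\in\MM_{ij}(x)$. Such a $Y$ has $\ell_Y(x)\le L$ and $d_Y(x,y)>R_j/2$, so it is large for both points. If $Y\prec Z\in\HH_j(x)$, then $Z$ is near, hence large for both, and this again contradicts Lemma~\ref{lists}(iii). The claim follows.

Lemma~\ref{average}, with the pairs $(i,j)$ as indices, shows that $\Psi=\frac1{N'}\sum_j\Psi_{R_j}$ has norm at most $C_0^\kappa+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $F\subseteq\ga$ be finite. We show by downward induction on $\xi=\kappa,\dots,-1$ that there is a function $\varphi_\xi$, equal to $1$ on $F$ and supported in a member of $\E_\xi$, whose Herz--Schur norm is at most $(C_0^\kappa+1)^{\kappa-\xi}$. As $P_S=\ga$, we may take $\varphi_\kappa=1$.

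Given $\varphi_\xi$ with $\xi\ge0$, choose $L$ so that its support lies in $\Omega^L$, and take $\Psi$ from Proposition~\ref{step}. Put $\varphi_{\xi-1}(g)=\varphi_\xi(g)\Psi(e,g)$ on $\Omega^L$, and zero elsewhere. Vectors representing $\Psi$ on $\Delta_L$ define a kernel on all of $\ga\times\ga$, whose product with $\varphi_\xi(x^{-1}y)$ is $\varphi_{\xi-1}(x^{-1}y)$. This gives the norm bound.

The function $\varphi_{-1}$ has finite support, and the bound on its norm is independent of $F$.
\end{proof}

\section{The kernel attached to a domain}

In this section we prove Proposition~\ref{kernels}. Fix $L\ge1$. Throughout, $R$ is large in terms of $L$.

The relation $\rho(x,y)\le c$ has finite norm by Theorem~\ref{equality}. So does the relation $\ell_Y(y)\le c$ between $Y\in\YY$ and $y\in\ga$. Indeed, if we choose $z_Y\in\ga_Y$, it says that $z_Y^{-1}y\in\Stab(A)\Omega^c$, and only finitely many representatives $A$ occur.

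\begin{proof}[Proof of Proposition~\ref{kernels} for $\xi=0$]
For $(x,y)\in\Delta_L$ let $\NN$ be the set of integers $n$ which minimize $\rho(T_Y^nx,y)$. The minimum is at most $L$. By Lemma~\ref{delete}(i), a geodesic realizing it has no $Y$-step. Hence \eqref{path} and (P4) give
\begin{equation}\label{twist}
|n+\tau_Y(x)-\tau_Y(y)|\le D:=B(L+2),\quad\text{for $n\in\NN$.}
\end{equation}
Let $f_R=(2R+1)^{-1}\,1_{[-2R,2R]}*1_{[-R,R]}$ on $\Z$. This function is even, equals $1$ on $[-R,R]$, and vanishes off $[-3R,3R]$. Define $\psi_{Y,R}(x,y)$ to be the mean of $f_R$ over $\NN$. It is symmetric and satisfies (i). For $n\in\NN$, the numbers $|n|$ and $d_Y(x,y)$ differ by at most $D+B$. Moreover, $d_Y(x,y)\le B(L+1)$ if $\ell_Y(x)$ or $\ell_Y(y)$ exceeds $L$. This gives (ii).

Put $b=\tau_Y(y)-\tau_Y(x)$ and $\NN'=\NN-b\subseteq[-D,D]$. Since
\[
\rho(T_Y^{b+s}x,y)=\rho\big(T_Y^{s-\tau_Y(x)}x,\;T_Y^{-\tau_Y(y)}y\big),
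\]
the set $\NN'$ is determined by boundedly many relations, each obtained from some $\rho\le\ell$, with $\ell\le L$, by maps on the rows and columns. The sets on which $\NN'$ is constant thus have norms bounded in terms of $L$. By Lemma~\ref{schur}(vi), the kernel $f_R(b)$ has norm at most $\sqrt2$, while $f_R(b+s)-f_R(b)$ has norm at most $(2D/(2R+1))^{1/2}$ for $|s|\le D$. By Lemma~\ref{schur}(iv), $\|\psi_{Y,R}\|\le2$ for large $R$. This is (iii).

In (iv), either $\ell_Y(y)>L$ and the kernel equals $1$, or $d_Y(e,y)\le\theta(L)$. In the latter case \eqref{twist} shows that each $n\in\NN$ has the form $s-\tau_Y(x)$, with $|s|\le D+\theta(L)+B$. So the kernel is determined by the row, the relation $\ell_Y(y)\le L$, and the relations $\rho(T_Y^{s-\tau_Y(x)}x,y)\le\ell$ for these $s$ and $\ell\le L$. Apply Lemma~\ref{schur}(v).
\end{proof}

For the other domains we need a finiteness property of curve graphs. Fix a vertex $o$ of $\CC(Y)$, and let $(\cdot|\cdot)$ be the Gromov product based at $o$. Choose an integer $\delta$, independent of $Y$, such that $(a|c)\ge\min\{(a|b),(b|c)\}-\delta$ for all vertices. For each vertex $a$ choose a geodesic $\gamma_a$ from $o$ to $a$.

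\begin{lem}\label{neck}
There are integers $k$ and $n_0$, depending only on $S$, with the following property. For each vertex $a$ and integer $0\le s\le d(o,a)$ there is a set $V(a,s)$ of at most $n_0$ vertices, containing $\gamma_a(s)$ and lying within distance $k$ of it, such that any two vertices $v,v'$ with
\[
(v|a)\ge s+k\quad\text{and}\quad(v'|a)\le s-k
\]
are joined by a geodesic meeting $V(a,s)$.
\end{lem}

\begin{proof}
By hyperbolicity there is an integer $r$ such that any geodesic from $v$ to $v'$ passes within $r$ of $\gamma_a(t)$ whenever $(v'|a)\le t\le(v|a)$. We claim that, for suitable $k$, if $c$ is the midpoint of a geodesic $[c^-,c^+]$ of length $2k$, then there is a set of bounded cardinality, within distance $k$ of $c$, which meets some geodesic between any two points of the $r$-balls about $c^-$ and $c^+$. The lemma follows by taking $c^\pm=\gamma_a(s\pm k)$ and replacing a subsegment of $[v,v']$. If $s-k$ or $s+k$ is out of range, the hypothesis on $v,v'$ cannot hold.

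Let $\xi(Y)\ge2$. Any two vertices are joined by a tight geodesic \cite{MM2}. Bowditch \cite[Theorem~1.2]{Bow} proves that the tight geodesics between the two $r$-balls have, in total, a bounded number of vertices within any fixed distance of $c$, provided $k-r$ is large enough. Each of them passes within a fixed distance of $c$ by hyperbolicity, and the claim follows.

If $\xi(Y)=1$, then $\CC(Y)$ is the Farey graph. Consider the edges of the Farey tessellation which separate $c^-$ from $c^+$. Each has an endpoint on $[c^-,c^+]$, and consecutive ones share a vertex. Hence one of them has both endpoints within distance $2$ of $c$. These two vertices separate the $r$-balls when $k>r+2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{kernels} for $\xi\ge1$]
We begin by replacing the subsurface projection with a version to which Theorem~\ref{equality} applies. Choose a vertex $a_A\in\CC(A)$ for each non-annular $A\in\RR$. If $A$ represents $Y$ and $\ell_Y(x)\le L$, put
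\[
\alpha_Y(x)=\{za_A:z\in\ga_Y,\ \rho(x,z)=\ell_Y(x)\}\subseteq\CC(Y).
\]
This is equivariant. A geodesic from $x$ to such a point $z$ has no $Y$-step. So by \eqref{path} there is an integer $D$, depending on $L$, with
\begin{equation}\label{alpha}
\diam(\alpha_Y(x)\cup\pi_Y(x))\le D.
\end{equation}
For subsets of $\CC(Y)$, the letter $d$ will denote the least distance. We need two kinds of relations:
\begin{itemize}
\item[(R1)] $d(t,t')\le c$, between vertices of $\CC(Y)$;
\item[(R2)] $\ell_Y(y)\le L$ and $d(t,\alpha_Y(y))\le c$, between pairs $(Y,t)$, with $t\in\CC(Y)$, and elements $y\in\ga$.
\end{itemize}
Write $(Y,t)=(zA,za')$, with $a'$ in a finite set of orbit representatives. Then Lemma~\ref{balls}(i) and Theorem~\ref{equality} bound the norm of (R1) in terms of $S$ and $c$ alone. When $\ell_Y(y)=\ell\le L$, the relation (R2) says that
\[
z^{-1}y\in\{s\in\Stab(A):d(a',sa_A)\le c\}\,\Omega^\ell .
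\]
So the norm of (R2) is bounded in terms of $S$, $L$ and $c$.

Put $w=R^{-2}\,1_{[R,2R)}*1_{[0,R)}$ on $\Z$, and $\phi_R(n)=\sum_{n'\ge n}w(n')$. The function $w$ is supported in $[R,3R)$ and has sum $1$. Define
\[
\psi_{Y,R}(x,y)=\phi_R\big(d(\alpha_Y(x),\alpha_Y(y))\big)
\]
when $\ell_Y(x),\ell_Y(y)\le L$, and $\psi_{Y,R}(x,y)=1$ otherwise. Symmetry and (i) are clear, and (ii) follows from \eqref{path} and \eqref{alpha}.

For the other two properties take $o\in\pi_Y(e)$. Write $\alpha=\alpha_Y(x)$, $\beta=\alpha_Y(y)$, $h(x)=d(o,\alpha)$ and $h(y)=d(o,\beta)$. For each $x$ choose a point $a\in\alpha$ nearest to $o$, and let $b$ be the corresponding point of $\beta$. Every $v\in\alpha$ satisfies $(v|a)\ge h(x)-D$. Lemma~\ref{neck} therefore has the following consequence. If $h(x)\ge s+k+D$ and $h(y)\le s-k-D$, then
\begin{equation}\label{through}
d(\alpha,\beta)=\min_{t\in V(a,s)}\big(d(\alpha,t)+d(t,\beta)\big).
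\end{equation}
We enumerate each $V(a,s)$, with repetitions, by $1,\dots,n_0$.

\smallskip
We verify (iv) first. The kernel equals $1$ unless $\ell_Y(x),\ell_Y(y)\le L$. In that case $d_Y(e,y)\le\theta(L)$, so $h(y)\le\theta(L)+D$. Put $s=\theta(L)+2D+k$. If $h(x)<s+k+D$, then $d(\alpha,\beta)\le R$ and the kernel equals $1$. Otherwise \eqref{through} applies, and the numbers $d(t,\beta)$ in it are at most $2s$. So the kernel is determined by the row, the relation $\ell_Y(y)\le L$, and a number of relations (R2) which does not depend on $R$. Lemma~\ref{schur}(v) gives (iv).

\smallskip
We turn to (iii). Let $X=\{x:\ell_Y(x)\le L\}$. It is enough to bound the norm of $\phi_R(d(\alpha,\beta))$ on $X\times X$ independently of $L$. For $m\in\Z$ let $\chi_m$ be the characteristic function of the relation $d(\alpha,\beta)\le h(x)+h(y)-m$. Then
\begin{equation}\label{expand}
\phi_R(d(\alpha,\beta))=\sum_{m\in\Z}w(h(x)+h(y)-m)\,\chi_m(x,y).
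\end{equation}
The first factor of each term has norm at most $1/R$, by Lemma~\ref{schur}(vi).

Call $x$ {\it active\/} for $m$ if $-D\le2h(x)-m\le6R+D$. Since $d(\alpha,\beta)\ge|h(x)-h(y)|-D$, the $m$th term vanishes unless both $x$ and $y$ are active. Each point is active for at most $7R$ values of $m$.

For $m\le0$ we have $\chi_m=1$, and we call every point {\it high}. For $m\ge1$ put
\[
s=\lceil m/2\rceil+2k+3\delta,
\]
and call $x$ {\it high\/} if $h(x)\ge s+k+D$, and {\it low\/} otherwise. A point is both active and low for at most $c_1$ values of $m$, where $c_1$ does not depend on $R$. We split each term of \eqref{expand} according to whether $x$ and $y$ are high or low. For $t\in\CC(Y)$ write $q(x,t)=h(x)-d(\alpha,t)$. Note that
\[
|q(x,t)-s|\le k\ \text{ for } t\in V(a,s),\qquad q(x,\gamma_a(s))\ge s .
\]

{\it Both points high.} Let $m\ge1$. We claim that $\chi_m(x,y)=1$ if and only if
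\begin{equation}\label{local}
d(t,t')\le q(x,t)+q(y,t')-m\quad\text{for some $t\in V(a,s)$, $t'\in V(b,s)$.}
\end{equation}
The triangle inequality shows that \eqref{local} is sufficient. For the converse there are two cases.

If $(a|b)\ge s-2k-\delta$, take $t=\gamma_a(s)$ and $t'=\gamma_b(s)$. Then $(t|t')\ge s-2k-3\delta\ge m/2$. So $d(t,t')\le2s-m$, and \eqref{local} holds.

If $(a|b)<s-2k-\delta$, choose $v\in\alpha$ and $v'\in\beta$ realizing $d(\alpha,\beta)$. Both $(v|a)$ and $(v'|b)$ are at least $s+k$. Hence $(v'|a)\le(a|b)+\delta\le s-k$, and some geodesic from $v$ to $v'$ passes through a point $t\in V(a,s)$. Now $(t|b)\le(a|b)+k\le s-k$, so some geodesic from $v'$ to $t$ passes through a point $t'\in V(b,s)$. Thus
\[
d(\alpha,\beta)\ge d(\alpha,t)+d(t,t')+d(t',\beta),
\]
and $\chi_m(x,y)=1$ implies \eqref{local}. This proves the claim.

The right side of \eqref{local} is at most $6k+6\delta+1$. So $\chi_m$ is determined by the row, by the integers $q(y,t')-s\in[-k,k]$, and by relations (R1) with $c\le6k+6\delta+1$. By Lemma~\ref{schur}(v), its norm on pairs of high points is at most a constant $C'\ge1$ depending only on $S$. By Lemma~\ref{schur}(iii), these pairs contribute at most $7C'$ to the norm of \eqref{expand}.

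{\it Both points low.} Here $h(x)+h(y)-m<R$, so the term vanishes.

{\it One point high and one low.} Suppose that $y$ is low and active, and put $s'=s+2k+2D$. Then $h(y)\le s'-k-D$. For large $R$ the term vanishes unless $h(x)\ge s'+k+D$. On the remaining rows, \eqref{through} shows that $\chi_m(x,y)=1$ if and only if
\[
d(t,\beta)\le q(x,t)+h(y)-m\quad\text{for some $t\in V(a,s')$.}
\]
The right side is bounded above, and $h(y)-\lceil m/2\rceil$ is bounded, independently of $m$ and $R$. Using (R2) and Lemma~\ref{schur}(v), we see that $\chi_m$ has norm at most a constant $c_2$ on these pairs, where $c_2$ does not depend on $m$ or $R$. By Lemma~\ref{schur}(iii), their contribution is at most $c_2\sqrt{7Rc_1}/R$. The same holds with $x$ and $y$ interchanged.

The constants $c_1$ and $c_2$ depend on $L$, but these last contributions tend to zero as $R\to\infty$. Hence \eqref{expand} has norm at most $7C'+1$ for large $R$. Finally,
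\[
\psi_{Y,R}=1+\big(\phi_R(d(\alpha,\beta))-1\big)1_{X\times X}
\]
on $\Delta_L$, so (iii) holds with $C_0=7C'+3$. This constant serves for $\xi=0$ as well.
\end{proof}

\section{Approximation properties and Cartan subalgebras}

Weak amenability is the missing hypothesis in several theorems about operator algebras. We record two consequences.

\begin{thm}
Let $H$ be a subgroup of the mapping class group of a connected orientable surface of finite type. Then $C_r^*(H)$ has the completely bounded approximation property, the von Neumann algebra of $H$ has its weak$^*$ version, and $H$ has the approximation property of Haagerup and Kraus.
\end{thm}

\begin{proof}
The group $H$ is weakly amenable by Theorem~\ref{main}. The first two properties are equivalent to this \cite{Haa}, and the third follows from it \cite{HK}.
\end{proof}

\begin{thm}
Let $\ga$ be the mapping class group of a closed orientable surface of genus at least $3$. Suppose that it acts freely and ergodically on a standard probability space $X$, preserving the measure.
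\begin{enumerate}
\item Every Cartan subalgebra of $L^\infty(X)\rtimes\ga$ is unitarily conjugate to $L^\infty(X)$.
\item Any free ergodic probability measure preserving action of a countable group with an isomorphic crossed product is virtually conjugate to the given action.
\end{enumerate}
\end{thm}

\begin{proof}
Horbez, Huang and L\'ecureux show that $\ga$ is properly proximal \cite{HHL}. Boutonnet, Ioana and Peterson, building on \cite{PV}, prove (i) for every group which is properly proximal and weakly amenable \cite{BIP}. By (i), an isomorphism of crossed products yields an orbit equivalence. Kida's rigidity theorem \cite{Kida2} says that a free ergodic action orbit equivalent to one of $\ga$ is virtually conjugate to it.
\end{proof}

\section{Remarks}

\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item The proof bounds the Cowling--Haagerup constant of $\Mod(S)$ by $(C_0^\kappa+1)^{\kappa+1}$. We have no explicit value for $C_0$, since the proof of Theorem~\ref{equality} is by contradiction. Our functions are not positive definite, and we make no claim about the Haagerup property or property~(T).
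\item The base point $e$ enters the selectors, the sets $\LL_W(x)$ and the kernels $v_{ij}$. It does not enter the definitions of $\psi_{Y,R}$ or $\Psi_R$. This separation is what allows non-invariant kernels, of the kind used in \cite{GK}, to give information about multipliers of $\crg$.
\item The argument uses more than coarse geometry. Theorem~\ref{equality} depends on the fact that disjointly supported classes commute, and Lemma~\ref{neck} is a statement about exact distances. We do not know whether all hierarchically hyperbolic groups are weakly amenable.
\end{enumerate}

\end{document}
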